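\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}

\def\1{\mathbf 1}
\def\R{\mathbb R}
\def\bZ{\mathbb Z}
\def\bN{\mathbb N}
\def\E{\mathbb E}
\def\bP{\mathbb P}
\def\fE{\mathbf E}
\def\fP{\mathbf P}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\fh{\mathfrak h}
\def\e{\varepsilon}
\def\dd{\mathrm d}

\begin{document}

\title[The Weinrib--Halperin prediction for the pinning model]{On the Weinrib--Halperin prediction for the disordered pinning model without Wick ordering}
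\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the disordered pinning model with renewal exponent $\alpha\in(0,1)$, in an environment whose correlations decay like $n^{2H-2}$ with $H\in(\frac12,1)$. The Gibbs weights are the ordinary ones, and the environment need not be Gaussian.

We prove that $\alpha+H=1$ is the threshold for the relevance of weak disorder, as predicted by Weinrib and Halperin. If $\alpha+H>1$, disorder of strength $\beta$ rounds the critical singularity of the quenched free energy by an amount of exact order $\beta^{1/(\alpha+H-1)}$. In this whole range, after a deterministic shift of the external field, the partition function, the polymer measure and the free energy have universal scaling limits. If $\alpha+H\le1$, the rounding is smaller than every power of $\beta$, and it is at most $e^{-c/\beta^2}$ if $\alpha+H<1$. A scaling limit of the ordinary partition function was previously known only for $\alpha+H>\frac32$.
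\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The subject of this paper is the disordered pinning model
\begin{equation}\label{e:model}
\frac{\dd\fP^{\omega,h}_{N,\beta}}{\dd\fP}(\tau)=\frac1{Z^{\omega,h}_{N,\beta}}\exp\Big\{\sum_{n=0}^{N-1}(\beta\omega_n+h)\1_{\{n\in\tau\}}\Big\},
\end{equation}
where $\beta>0$, $h\in\R$, and $\tau=\{0=\tau_0<\tau_1<\cdots\}$ is a recurrent renewal process with
\begin{equation}\label{e:K}
K(n):=\fP(\tau_1=n)>0\quad(n\ge1),\qquad K(n)\sim c_Kn^{-1-\alpha},\qquad\alpha\in(0,1).
\end{equation}
The environment is $\omega_n=\varphi(\zeta_n)$. Here $\{\zeta_n\}_{n\in\bZ}$ is a stationary sequence of jointly Gaussian standard normal variables, with law $\bP$ and covariance
\begin{equation}\label{e:gamma}
\gamma(n):=\E[\zeta_0\zeta_n]\sim c_\gamma|n|^{2H-2},\qquad c_\gamma>0,\quad H\in(\tfrac12,1),
\end{equation}
and $\varphi$ is a Lipschitz function with $\E[\varphi(\zeta_0)]=0$ and $c_\varphi:=\E[\varphi'(\zeta_0)]>0$. The Gaussian environment $\varphi(x)=x$ and the bounded environment $\varphi=\tanh$ are examples. We write
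\[
\theta:=\alpha+H-1,\qquad\kappa_N:=\fP(\tau_1>N)\sim\frac{c_K}{\alpha}N^{-\alpha},\qquad c_*:=\frac{\alpha\, c_\varphi\sqrt{c_\gamma}}{c_K}.
\]
According to Weinrib and Halperin \cite{WH83}, weak disorder should be relevant for $\theta>0$ and irrelevant for $\theta<0$.

\subsection{Main results and literature review}

The quenched free energy
\[
F(\beta,h):=\lim_{N\to\infty}\frac1N\log Z^{\omega,h}_{N,\beta}
\]
exists almost surely, is deterministic, and is convex and non-decreasing in $h$ (see \cite[Chapter 4]{Gia07}). The homogeneous free energy $F_0:=F(0,\cdot)$ vanishes on $(-\infty,0]$, and $F_0(u)\sim c\,u^{1/\alpha}$ as $u\downarrow0$.

Relevance cannot be tested here by comparing critical exponents at fixed $\beta$. Indeed, Berger \cite{Ber13} proved that in a Gaussian environment with $\gamma\ge0$, rare regions make $F(\beta,h)$ positive for every $h$. We therefore measure by how much the singularity of $F_0$ is rounded.

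\begin{definition}[Rounding]\label{def:R}
For $\eta\in(0,1)$, the \emph{rounding} of the transition is
\[
\cR_\eta(\beta):=\inf_{h\in\R}\,\sup_{u\in\R}\Big\{\big|F(\beta,h+u)-F_0(u)\big|-\eta F_0(u)\Big\}.
\]
\end{definition}

Thus, up to a shift and a relative error $\eta$, the quenched free energy follows the homogeneous one down to the level $\cR_\eta(\beta)$. Since $1/F_0$ is the homogeneous correlation length, $1/\cR_\eta(\beta)$ is the length up to which the homogeneous critical behavior is seen. For i.i.d.\ Gaussian disorder and $\alpha<\frac12$, the irrelevance theorems of \cite{Ale08,Ton08} amount to $\cR_\eta(\beta)=0$ for small $\beta$.

Our first theorem locates the threshold.

\begin{theorem}[Weinrib--Halperin criterion]\label{thm:WH}
For every $\eta\in(0,1)$ there are $c,C>0$ such that, for all small $\beta$:
\begin{enumerate}
\item if $\alpha+H>1$, then $c\beta^{1/\theta}\le\cR_\eta(\beta)\le C\beta^{1/\theta}$;
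\item if $\alpha+H=1$, then $\cR_\eta(\beta)\le\exp(-c\beta^{-2/5})$;
\item if $\alpha+H<1$, then $\cR_\eta(\beta)\le\exp(-c\beta^{-2})$.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts (2) and (3) are proved in Section~\ref{sec:irr}, and part (1) in Section~\ref{sec:free}.
\end{proof}

\begin{remark}\label{rem:Berger}
The rounding in (2) and (3) does not vanish in general. For a Gaussian environment with $\gamma\ge0$, it is shown in \cite{Ber13} that $F(\beta,-1)\ge\exp(-C\beta^{-2/(2H-1)})$. By \eqref{e:trivial}, only shifts $h\ge-1$ compete in Definition~\ref{def:R} when $\beta$ is small, so the same lower bound holds for $\cR_\eta(\beta)$.
\end{remark}

For $\theta>0$ we also describe the model inside the window where the rounding takes place. The function $F(\beta,\cdot)$ is convex and tends to $0$ at $-\infty$ and to $\infty$ at $+\infty$. Hence there is a unique $h_*(\beta)$ with
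\[
F(\beta,h_*(\beta))=(c_*\beta)^{1/\theta}.
\]
Let $\mathbf Q^{\omega,h}_{N,\beta}$ be the law under \eqref{e:model} of the path $s\mapsto(\tau_{\lfloor s/\kappa_N\rfloor}/N)\wedge1$ in the Skorohod space $D[0,\infty)$.

\begin{theorem}[Universal scaling limit]\label{thm:limit}
Assume $\alpha+H>1$. Let $N\to\infty$ with
\[
c_*\beta N^\theta\to\hat\beta\in(0,\infty),\qquad\frac{h-h_*(\beta)}{\kappa_N}\to\hat h\in\R .
\]
\begin{enumerate}
\item The pair $(Z^{\omega,h}_{N,\beta},\mathbf Q^{\omega,h}_{N,\beta})$ converges in distribution to a pair $(\cZ,\mathbf Q)$ whose law depends only on $(\alpha,H,\hat\beta,\hat h)$. The variable $\cZ$ is almost surely in $(0,\infty)$, and its law has unbounded support.
\item $NF(\beta,h)\to\cF(\hat\beta,\hat h)$, where the function $\cF$ depends only on $(\alpha,H)$ and is strictly positive. It tends to $0$ as $\hat h\to-\infty$, and $\cF(\hat\beta,\hat h)\sim(\hat h/\Gamma(1-\alpha))^{1/\alpha}$ as $\hat h\to\infty$.
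\end{enumerate}
\end{theorem}
\begin{proof}
The convergence comes from Propositions~\ref{prop:Z} and~\ref{prop:finite}. The proof is completed in Section~\ref{sec:free}.
\end{proof}

For $\theta\le0$, disorder that decays like any power of $N$ disappears in the limit.

\begin{theorem}\label{thm:trivial}
Assume either $\alpha+H<1$ and $\beta_N^2\log N\to0$, or $\alpha+H=1$ and $\beta_N^2(\log N)^5\to0$. Then there are $h_N\to0$ such that, in probability, $Z^{\omega,h_N}_{N,\beta_N}\to1$ and $\mathbf Q^{\omega,h_N}_{N,\beta_N}$ converges to the law of $\cY\wedge1$, where $\cY$ is the stable subordinator with L\'evy measure $\mu(\dd r):=\alpha r^{-1-\alpha}\dd r$.
\end{theorem}
\begin{proof}
See Section~\ref{sec:irr}.
\end{proof}

Our last result shows when the shift $h_*(\beta)$ is needed.

\begin{proposition}\label{prop:shift}
Assume $\alpha+H>1$ and let $\beta\to0$. If $\alpha+2H>2$, then $\beta^{-\alpha/\theta}h_*(\beta)$ has a finite limit. If $\alpha+2H<2$, then
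\begin{equation}\label{e:shift}
h_*(\beta)\sim-\frac{\beta^2}2\sum_{j\in\bZ}\fP(|j|\in\tau)\,\E[\omega_0\omega_j],
\end{equation}
and the series has a finite positive sum.
\end{proposition}
\begin{proof}
See Section~\ref{sec:shift}.
\end{proof}

Consequently, with the unshifted field $h=\hat h\kappa_N$, the partition function in Theorem~\ref{thm:limit} converges if $\alpha+2H>2$ and tends to infinity if $\alpha+2H<2$.

Let us describe the method. Moments of the partition function are of little use, because in the Gaussian case the annealed free energy is infinite. A chaos expansion would need a number of counterterms that diverges as $\theta\downarrow0$. We use neither. We fix a length $M$ and look for a stationary field $\psi$, the \emph{corrector}, such that $e^\psi$ is nearly invariant under the transfer operator. This is a nonlocal Hamilton--Jacobi equation, and we truncate its nonlinearity. The linearized equation is then a small perturbation of the renewal equation in \emph{every} environment. As a result, $\psi$ is a Lipschitz function of the Gaussian field, with a constant of order $\beta M^\theta$ if $\theta>0$ and of order $\beta$ if $\theta<0$.

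The whole renormalization is contained in the one condition $\E[\psi]=0$, which selects $h$. Gaussian concentration shows that the truncation is inactive with high probability. A Doob transform by $e^\psi$ then turns the polymer into a Markov chain whose jump law is uniformly close to $K$. For the scaling limit, we use the Poincar\'e inequality to view $\psi$ as the fixed point of a contraction that contains no counterterm.

Several of these ideas come from elsewhere. An exponential change of unknown was used by Hairer and Labb\'e \cite{HL15} for the planar parabolic Anderson model. Massive correctors and their estimation by a spectral gap inequality are standard in homogenization; see \cite{GO11}. The principle that the Malliavin derivative and the mean control and characterize renormalized objects is taken from \cite{LOTT,Tem}, where it is applied to each term of an expansion. Chatterjee and Dunlap \cite{CD20} applied the Poincar\'e inequality to a Cole--Hopf solution to obtain tightness. For a recent construction of nonlocal Anderson operators in the continuum by flow equations, see \cite{FMM}.

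\begin{notations}
We write $\nabla_rf(n):=f(n+r)-f(n)$ and $[x]_d:=(x\wedge d)\vee(-d)$. The norm of $\ell^p(\bZ)$ or $L^p(\R)$ is $\|\cdot\|_p$. In discrete settings, intervals consist of integers. Unless we say otherwise, the constants $c,C$ depend only on $K,\gamma,\varphi$. For $r\ge1$ we set
\[
s_r:=r^\theta\ \text{ if }\theta>0,\qquad s_r:=\log(3r)\ \text{ if }\theta=0,\qquad s_r:=1\ \text{ if }\theta<0 .
\]
\end{notations}

\subsection{Earlier work on the Weinrib--Halperin prediction}

For i.i.d.\ disorder and $\alpha\in(\frac12,1)$, the scaling limits of the partition function, the polymer measure and the free energy were obtained in \cite{CSZ17}, \cite{CSZ16} and \cite{CTT17}, respectively. These works use the intermediate disorder regime introduced in \cite{AKQ14}. Theorem~\ref{thm:limit} gives counterparts of these three limits for non-summable correlations.

The study of such correlations began with \cite{Ber13,Ber14}. There the transition was shown to be destroyed or drastically changed by rare regions, and it was noted in \cite{Ber13} that this leaves the prediction neither confirmed nor refuted. Li, Song, Wei and Zhang \cite{LSWZ25} proved convergence of $Z^{\omega,h}_{N,\beta}$ for Gaussian disorder when $\alpha+H>\frac32$.

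The other results we know of in this direction concern the \emph{Wick-ordered} model. In that model, half the variance of the energy of $\tau$ is subtracted from the Hamiltonian, which adds a long-range self-repulsion to \eqref{e:model}. Its partition function converges for $\alpha>\frac12$ \cite{LSWZ25}. For $\alpha\le\frac12$ its continuum version is the Skorohod equation
\begin{equation}\label{e:she}
\partial_tu=-(-\Delta)^{\rho/2}u+\beta u\,\delta_0(x)\xi(t),\qquad\rho=\tfrac1{1-\alpha}.
\end{equation}
This equation was solved in $L^1$ for $\alpha+2H>2$ in \cite{LSWZ26}, which is our starting point. Song, Wang and Wei \cite{SWW26} then proved convergence of the Wick-ordered partition function under the same condition. Both papers ask whether disorder is relevant in the whole range $\alpha+H>1$, and how irrelevance should be formulated and proved when $\alpha+H<1$.

\subsection{Contributions and discussions}

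Our results bear on these questions as follows.
\begin{enumerate}
\item Theorems~\ref{thm:WH}, \ref{thm:limit} and~\ref{thm:trivial} answer both questions for the original model \eqref{e:model}. They apply to the infinite-volume free energy and to the polymer measure, as well as to the partition function.
\item Gaussianity of $\omega$ is not needed, and the limits do not depend on $\varphi$. A universality of this kind was conjectured for the Wick-ordered model in \cite{SWW26}.
\item It was suggested in \cite{LSWZ26} that the line $\alpha+2H=2$ is critical in some sense. By Proposition~\ref{prop:shift}, for the model \eqref{e:model} it is the line beyond which the shift of the field is much larger than the critical window. The right-hand side of \eqref{e:shift} is the expression found by Poisat \cite{Poi13} for the annealed critical point under fast decaying correlations, although no such point exists for Gaussian disorder satisfying \eqref{e:gamma}.
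\end{enumerate}

The following points are not settled here.
\begin{enumerate}
\item We do not find the order of $\log\cR_\eta(\beta)$ for $\theta\le0$; compare Theorem~\ref{thm:WH} with Remark~\ref{rem:Berger}. In particular, we do not decide whether disorder is marginally relevant at $\theta=0$.
\item We assume a pure power law in \eqref{e:K}, without a slowly varying factor.
\item For $\alpha\le\frac12$, the limit $\cZ$ formally corresponds to a renormalized Stratonovich version of \eqref{e:she}. We neither use nor prove this interpretation, and we make no claim about the Skorohod equation.
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{sec:pre} collects Gaussian inequalities and finite-volume bounds. Section~\ref{sec:corr} constructs the corrector and the Doob transform. Sections~\ref{sec:irr} and~\ref{sec:rel} treat the regimes $\theta\le0$ and $\theta>0$. Three lemmas that involve no disorder are in Appendix~\ref{sec:app}.

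\section{Preliminaries}\label{sec:pre}

\subsection{Gaussian analysis}
Let $\cH$ be the completion of $C_c^\infty(\R)$ for the norm given by $\|f\|_\cH^2=\iint f(s)f(t)|s-t|^{2H-2}\dd s\dd t$, and let $\xi$ be an isonormal process on $\cH$. We realize $\zeta_n=\xi(e_n)$ with vectors $e_n\in\cH$ such that $\langle e_n,e_k\rangle_\cH=\gamma(n-k)$. The Hardy--Littlewood--Sobolev inequality gives
\begin{equation}\label{e:HLS}
\|f\|_\cH\le C\|f\|_{1/H},\qquad\Big\|\sum_kf(k)e_k\Big\|_\cH\le C\|f\|_{1/H}
\end{equation}
for functions on $\R$ and on $\bZ$, respectively.

Let $D$ be the Malliavin derivative. For $X\in\mathbb D^{1,2}$ we have the Poincar\'e inequality $\mathrm{Var}(X)\le\E\|DX\|_\cH^2$ and the concentration inequality
\begin{equation}\label{e:conc}
\|DX\|_\cH\le s\ \text{ a.s.}\quad\Longrightarrow\quad\bP(|X-\E X|>x)\le2e^{-x^2/(2s^2)};
\end{equation}
see \cite{Nua06,Ust95}. By the Poincar\'e inequality, $D$ is injective on centered variables and has closed range. Composing the orthogonal projection on this range with the inverse of $D$, we obtain a linear map
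\begin{equation}\label{e:I}
\mathcal I:L^2(\bP;\cH)\to L^2(\bP),\qquad\|\mathcal I\|\le1,\qquad\mathcal I(DX)=X-\E X.
\end{equation}

\subsection{Partition functions}
For integers $n<n'$, a \emph{path from $n$ across $n'$} is a sequence $n=y_0<\dots<y_{\sigma-1}<n'\le y_\sigma$. Its weight is
\[
\prod_{i<\sigma}e^{\beta\omega_{y_i}+h}K(y_{i+1}-y_i).
\]
Let $Z(n,n')$ be the total weight of these paths, and put $Z(n,n')=1$ for $n\ge n'$. Then $Z^{\omega,h}_{N,\beta}=Z(0,N)$. For $n\le k$, let $Z^{\rm c}(n,k)$ be the total weight of the sequences from $n$ that end exactly at $k$, multiplied by $e^{\beta\omega_k+h}$. Set
\[
Z_N^*:=\max_{n\ge0}Z(n,N),\qquad A_N:=N^{-1-\alpha}\sum_{0\le n\le k<N}Z^{\rm c}(n,k).
\]
For $0\le n<N$ we have $Z(n,N)=\sum_{k=n}^{N-1}Z^{\rm c}(n,k)\kappa_{N-1-k}$. This gives the first two of the elementary bounds
\begin{equation}\label{e:crude}
N^{-1-\alpha}Z(0,N)\le A_N\le CZ_N^*,\qquad|\log Z(n,N)|\le\sum_{k=0}^{N-1}|\beta\omega_k+h|.
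\end{equation}
Comparing weights path by path also gives
\begin{equation}\label{e:trivial}
|F(\beta,h+u)-F_0(u)|\le C\beta+|h|.
\end{equation}
Part (2) of the next lemma is the rare-stretch strategy of \cite{GT06}.

\begin{lemma}\label{lem:blocks}
There is $C$ such that the following holds for all $N,\beta,h$.
\begin{enumerate}
\item $\E\log A_N-C\le NF(\beta,h)\le\E\log Z_N^*$.
\item If $\bP(\log A_N\ge t)\ge p>0$ and $t\ge C+2\log(1/p)$, then $NF(\beta,h)\ge p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cut $[0,LN)$ into the blocks $[iN,(i+1)N)$. The environment is mixing, so the sequence of blocks is ergodic. By the Markov property, $Z(0,LN)$ is at most the product of the $L$ translates of $Z^*_N$. This gives the upper bound.

Let $0=i_0<i_1<\dots<i_k<L$. The paths that visit exactly the blocks $i_1,\dots,i_k$ after leaving the site $0$ have total weight at least
\[
e^{\beta\omega_0+h}\kappa_{LN}\prod_{j=1}^kc\,(i_j-i_{j-1})^{-1-\alpha}A_N^{(i_j)},
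\]
where $A_N^{(i)}$ is the translate of $A_N$ to block $i$. Taking all blocks proves (1). Now take the blocks with $\log A^{(i)}_N\ge t$, which have a density $p'\ge p$. Jensen's inequality for the gaps gives $NF\ge p'(t+\log c-(1+\alpha)\log(1/p'))$, and (2) follows.
\end{proof}

\section{The corrector and the Doob transform}\label{sec:corr}

In this section $M\in\bN$ is fixed and $\kappa=\kappa_M$. No constant depends on $M$.

\subsection{The truncated equation}
Let $\delta\in(0,\frac15]$ be a constant, small enough for Lemma~\ref{lem:D}, Proposition~\ref{prop:psi} and Lemma~\ref{lem:invariance}. For $1\le r\le M$ put
\[
\delta_r:=\delta(r/M)^{\theta/2}\ \text{ if }\theta>0,\qquad\delta_r:=\delta/s_M\ \text{ if }\theta\le0,\qquad f_r(x):=\int_0^x\exp([y]_{\delta_r})\dd y .
\]
Then $f_r(x)=e^x-1$ for $|x|\le\delta_r$, and $0\le f_r(x)-x\le x^2$ for all $x$. We consider the equation
\begin{equation}\label{e:HJ}
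\kappa\psi(n)=V_n+\sum_{r\le M}K(r)f_r(\nabla_r\psi(n)),\qquad V_n:=1-\exp\big(-[\beta\omega_n+h]_1\big),\qquad n\in\bZ.
\end{equation}

\begin{lemma}\label{lem:exist}
Equation \eqref{e:HJ} has a unique bounded solution. It is stationary, $\psi(n)\in\mathbb D^{1,2}$, and $\|D\psi(n)\|_\cH\le C\beta/\kappa$. There is a value of $h$ for which $\E[\psi(0)]=0$.
\end{lemma}
\begin{proof}
Solutions are the fixed points of
\[
\psi\longmapsto\psi+\tfrac12\Big(V-\kappa\psi+\sum_{r\le M}K(r)f_r(\nabla_r\psi)\Big).
\]
Since $0<f_r'\le2$, the partial derivatives of each coordinate of this map are nonnegative, and their sum is $1-\kappa/2$. The map is therefore a contraction of $\ell^\infty(\bZ)$. Start the iteration from $0$. Each iterate is stationary, and its value at a site is a Lipschitz function of finitely many $V_k$. By induction, its Malliavin derivative has norm at most $C\beta/\kappa$. The iterates converge uniformly, so stationarity and this bound pass to the limit.

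The uniform approximation also shows that $\psi(0)$ is bounded and is continuous under pointwise convergence of $V$. Hence $\E[\psi(0)]$ is continuous in $h$ and tends to $(1-e^{\mp1})/\kappa$ as $h\to\pm\infty$. These limits have opposite signs.
\end{proof}

Let $\fh_M=\fh_M(\beta)$ be the smallest $h$ with $\E[\psi(0)]=0$. From now on $\psi$ and $V$ refer to this value, and $W_n:=\beta\omega_n+\fh_M$. Taking expectations in \eqref{e:HJ} and using $\E[\nabla_r\psi(0)]=0$, we get
\begin{equation}\label{e:mean}
\E[V_0]=-\sum_{r\le M}K(r)\,\E\big[f_r(\nabla_r\psi(0))-\nabla_r\psi(0)\big].
\end{equation}

\subsection{The Malliavin derivative}
Set $a(n,r):=\exp([\nabla_r\psi(n)]_{\delta_r})$ for $r\le M$, and $a(n,r):=1$ for $r>M$. Note that $|a(n,r)-1|\le2\delta_r$ for $r\le M$. Let $G^a(n,k)$ be the expected time spent at $k$ by the continuous-time chain that starts at $n$, jumps from $y$ to $y+r$ at rate $K(r)a(y,r)$ for $r\le M$, and is killed at rate $\kappa$. On bounded functions, $G^a$ is the inverse of
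\[
\mathsf L^aw(n):=\kappa w(n)-\sum_{r\le M}K(r)a(n,r)\nabla_rw(n).
\]
Differentiating \eqref{e:HJ} gives $\mathsf L^aD\psi=DV$, that is,
\begin{equation}\label{e:Dpsi}
D\psi(n)=\beta\sum_kG^a(n,k)\,\nu_k\,e_k,\qquad\nu_k:=\varphi'(\zeta_k)e^{-W_k}\1_{\{|W_k|<1\}}.
\end{equation}
When $a\equiv1$, the Green function is $G(k-n)$, where $G:=\sum_{j\ge0}(K\1_{[1,M]})^{*j}$. We write $G_r:=G(\cdot-r)-G$. The next lemma is the central estimate of the paper.

\begin{lemma}\label{lem:D}
If $\delta$ is small enough, then almost surely, for all $n\in\bZ$ and $r\ge1$,
\[
\|D\psi(n)\|_\cH\le C\beta s_M,\qquad\|D\nabla_r\psi(n)\|_\cH\le C\beta s_r .
\]
Moreover, $|\fh_M|\le C\beta$ whenever $\beta s_M\le c$.
\end{lemma}
\begin{proof}
The $\nu_k$ are bounded. By \eqref{e:HLS} and \eqref{e:Dpsi}, it suffices to estimate the rows of $G^a$ and their differences in $\ell^{1/H}$.

\emph{The case $\theta\ge0$.} As operators, $\mathsf L^aG=I-\mathsf T$, where
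\[
\mathsf T(n,k)=\sum_{r\le M}K(r)(a(n,r)-1)G_r(k-n).
\]
By Lemma~\ref{lem:Green}, $|\mathsf T(n,k)|\le B(k-n)$ for the deterministic function
\[
B:=2\sum_{r\le M}K(r)\delta_r|G_r|,\qquad\|B\|_1\le C\sum_{r\le M}\frac{\delta_r}r\le C\delta\le\frac12 .
\]
Hence $G^a=G\sum_j\mathsf T^j$. In terms of rows,
\begin{equation}\label{e:rows}
G^a(n,\cdot)=(I-S)^{-1}G(\cdot-n),\qquad Sf:=\sum_{r\le M}K(r)\,G_r*\big((a(\cdot,r)-1)f\big).
\end{equation}
The operator $S$ has norm at most $\frac12$ on $\ell^{1/H}$. Therefore
\[
\|G^a(n,\cdot)\|_{1/H}\le2\|G\|_{1/H},\qquad\|G^a(n+r,\cdot)-G^a(n,\cdot)\|_{1/H}\le2\|G_r\|_{1/H},
\]
and Lemma~\ref{lem:Green} gives both bounds.

\emph{The case $\theta<0$.} Fix $\alpha'\in(\alpha,1-H)$ and let $U(x):=(1+x)^{\alpha'-1}\1_{\{x\ge0\}}$. Then $U\in\ell^{1/H}$. By Riemann sums, as $x\to\infty$,
\[
x^{1+\alpha-\alpha'}\sum_{r\ge1}K(r)\big(U(x)-U(x-r)\big)\longrightarrow c_K\int_0^\infty\frac{1-(1-s)^{\alpha'-1}\1_{\{s<1\}}}{s^{1+\alpha}}\dd s=\frac{c_K\Gamma(1-\alpha)\Gamma(\alpha')}{\alpha\Gamma(\alpha'-\alpha)},
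\]
which is positive. The same expression with absolute values in the sum stays bounded. Since $U\ge0$, we have at $n=k-x$
\[
\mathsf L^a[U(k-\cdot)](n)\ge\sum_{r\ge1}K(r)\big(U(x)-U(x-r)\big)-2\delta\sum_{r\ge1}K(r)\big|U(x)-U(x-r)\big|.
\]
If $\delta$ is small, the right-hand side is nonnegative for all $x$ larger than a constant $x_0$. Thus $U(k-\cdot)$ is a supermartingale for the chain until it enters $[k-x_0,\infty)$, and $k$ is visited with probability at most $U(x)/U(x_0)$. The mean holding time at $k$ is at most $2$. Hence $G^a(n,k)\le CU(k-n)$, which gives both bounds.

Finally, let $\beta s_M\le1$. By \eqref{e:mean} and the Poincar\'e inequality,
\[
|\E[V_0]|\le C\beta^2s_M\sum_rK(r)s_r\le C\beta,
\]
because $\theta<\alpha$. Also $|\E[V_0]-1+\exp(-[\fh_M]_1)|\le C\beta$. For small $\beta$ this forces $|\fh_M|\le C\beta$.
\end{proof}

For $N\in\bN$ and $\eta\in(0,\frac1{10}]$, let $\cG_M(N,\eta)$ be the event that
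\[
|\nabla_r\psi(n)|\le\delta_r,\quad|W_n|\le\eta\quad(0\le n<N,\ r\le M),\qquad|\psi|\le\eta\ \text{ on }[0,N+M).
\]

\begin{lemma}\label{lem:good}
We have
\[
\bP\big(\cG_M(N,\eta)^{\rm c}\big)\le
\begin{cases}
C(1+N/M)\exp\{-c\eta^2/(\beta M^\theta)^2\},&\theta>0,\\
C(N+M)\exp\{-c(\eta\wedge\delta_1)^2/(\beta s_M)^2\},&\theta\le0.
\end{cases}
\]
If $\theta>0$, then also
\begin{equation}\label{e:Holder}
\bP\Big(\max_{0\le n<N,\,r\le M}(M/r)^{\theta/2}|\nabla_r\psi(n)|>x\beta M^\theta\Big)\le C(1+N/M)e^{-cx^2}.
\end{equation}
\end{lemma}
\begin{proof}
We begin with \eqref{e:Holder}, where we may take $x\ge1$. Let $2^j\le M$. By \eqref{e:conc} and Lemma~\ref{lem:D}, the increment of $\psi$ over a dyadic interval of length $2^j$ exceeds $cx\beta M^\theta(2^j/M)^{\theta/2}$ in absolute value with probability at most $2\exp\{-c'x^2(M/2^j)^\theta\}$. There are at most $(N+M)2^{-j}$ such intervals in $[0,N+M]$. An interval of length $r$ splits into dyadic intervals, with at most two of each length $2^j\le r$. A union bound proves \eqref{e:Holder}.

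The first assertion is trivial unless $\beta s_M\le c\eta$. In that case $|\fh_M|\le\eta/2$, so $\bP(|W_n|>\eta)\le2e^{-c\eta^2/\beta^2}$. If $\theta\le0$, we take a union bound over these events and the events $\{|\psi(n)|>(\eta\wedge\delta_1)/2\}$. If $\theta>0$, we take a union bound over the events $\{|W_n|>\eta\}$, the events $\{|\psi(iM)|>\eta/2\}$, and the event in \eqref{e:Holder} with $N+M$ in place of $N$ and $x\beta M^\theta=\delta\eta$. Here we use that $Me^{-yM^{2\theta}}\le Ce^{-y}$ for $y\ge1$.
\end{proof}

\subsection{The Doob transform}
Let $\fP^\psi$ be the law of the discrete-time chain $Y$ that jumps from $n$ to $n+r$ with probability
\[
p(n,r):=\frac{K(r)a(n,r)}{Q(n)},\qquad Q(n):=\sum_{r\ge1}K(r)a(n,r).
\]
We always have $e^{-2/5}\le p(n,r)/K(r)\le e^{2/5}$.

\begin{proposition}\label{prop:Doob}
Let $h=\fh_M+u$ and $0\le n<n'\le N$. On $\cG_M(N,\eta)$, the weight of a path from $n$ across $n'$ equals $e^{u\sigma+\Theta}$ times its probability under $\fP^\psi$, where
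\begin{equation}\label{e:Theta}
\Theta:=\sum_{i<\sigma}\log\big(1+\kappa\psi(y_i)e^{W_{y_i}}\big)-\sum_{i<\sigma}\big(\psi(y_{i+1})-\psi(y_i)\big)\1_{\{y_{i+1}-y_i\le M\}}.
\end{equation}
On the same event,
\begin{equation}\label{e:Theta-bound}
|\Theta|\le2\eta\Big(\kappa\sigma+1+\frac{n'-n}M\Big),\qquad e^{-4\eta}\le\frac{p(k,r)}{K(r)}\le e^{4\eta}\quad(0\le k<N).
\end{equation}
\end{proposition}
\begin{proof}
For $0\le k<N$ no truncation is active in \eqref{e:HJ}, so that
\[
Q(k)=1+\sum_{r\le M}K(r)\big(e^{\nabla_r\psi(k)}-1\big)=e^{-W_k}+\kappa\psi(k).
\]
Hence
\begin{equation}\label{e:step}
e^{W_k+u}K(r)=p(k,r)\,e^u\big(1+\kappa\psi(k)e^{W_k}\big)\exp\big\{-\nabla_r\psi(k)\1_{\{r\le M\}}\big\},
\end{equation}
and we multiply over the steps of the path. Each logarithm in \eqref{e:Theta} is at most $2\eta\kappa$ in absolute value. The second sum telescopes along each run of jumps of size at most $M$, and there are at most $1+(n'-n)/M$ runs. The last claim follows from $e^{-2\eta}\le a(k,r)\le e^{2\eta}$.
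\end{proof}

By \eqref{e:Theta-bound}, Lemma~\ref{lem:sigma} applies to the number of steps $\sigma$. We record two consequences.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item Let $|h-\fh_M|\le\eta\kappa_M$, $0\le n<n'\le N$ and $n'-n\le M$. On $\cG_M(N,\eta)$,
\[
Z(n,n')\le1+C\eta,\qquad\sum_{n\le k<n'}Z^{\rm c}(n,k)\ge c(n'-n)^\alpha .
\]
\item If $\theta>0$, $m\le M$ and $\beta M^\theta\le c$, then $|\fh_m-\fh_M|\le C\beta m^\theta\kappa_m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Lemma~\ref{lem:sigma}(3) gives $\fE^\psi[e^{\kappa\sigma}]\le C$. By Jensen's inequality, $Z(n,n')\le e^{4\eta}\fE^\psi[e^{3\eta\kappa\sigma}]\le1+C\eta$. By \eqref{e:step}, the sum in the second claim is at least $c\sum_{i\ge0}e^{-\kappa i}\fP^\psi(\sigma>i)$. By Lemma~\ref{lem:sigma}(1), the terms with $i\le c(n'-n)^\alpha$ are bounded below.

(2) Since $\theta<\alpha$, it suffices to treat $M\le2m$ and to sum over dyadic scales. Take $\eta=C_1\beta M^\theta$, with $C_1$ so large that $\cG_m(m,\eta)\cap\cG_M(m,\eta)$ has positive probability, and work on this event. Call the two constants $\fh_-\le\fh_+$, and take $h=\fh_+$. Then $\log Z(0,m)\le C\eta$ by (1). Now apply Proposition~\ref{prop:Doob} with the corrector that belongs to $\fh_-$. Jensen's inequality and Lemma~\ref{lem:sigma} give
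\[
\log Z(0,m)\ge(\fh_+-\fh_-)\fE^\psi[\sigma]-C\eta\ge c(\fh_+-\fh_-)m^\alpha-C\eta.\qedhere
\]
\end{proof}

\section{On the regime \texorpdfstring{$\alpha+H\le1$}{alpha+H<=1}}\label{sec:irr}

In this regime the truncation stays inactive over stretched exponential lengths.

\begin{proof}[Proof of Theorem~\ref{thm:WH}(2) and (3)]
It suffices to bound $\cR_{C\eta}(\beta)$ for small $\eta$. Take $M=\lfloor\exp(c_\eta\beta^{-2})\rfloor$ if $\theta<0$, and $M=\lfloor\exp(c_\eta\beta^{-2/5})\rfloor$ if $\theta=0$. Let $N=M^2$ and $\cG=\cG_M(N,\eta)$. If $c_\eta$ and $\beta$ are small, then $\bP(\cG^{\rm c})\le M^{-2}$ by Lemma~\ref{lem:good}, and $|\fh_M|\le C\beta$.

Let $h=\fh_M+u$ with $0\le u\le u_0$, where $u_0=u_0(\eta)$ is small. By Proposition~\ref{prop:Doob} and Lemma~\ref{lem:sigma}(2), on $\cG$,
\[
\log Z_N^*\le(1+C\eta)NF_0(u+\kappa)+C_\eta M,
\]
and, if $u\ge\kappa$,
\[
\log Z(0,N)\ge(1-C\eta)NF_0(u-\kappa)-M.
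\]
By \eqref{e:crude} and the Cauchy--Schwarz inequality, $\cG^{\rm c}$ contributes at most $CN/M$ to the expectation of either logarithm. Lemma~\ref{lem:blocks}(1) and \eqref{e:crude} therefore give
\[
(1-C\eta)F_0(u-\kappa)-\frac{C_\eta}M\le F(\beta,\fh_M+u)\le(1+C\eta)F_0(u+\kappa)+\frac{C_\eta}M,
\]
the lower bound being trivial for $u<\kappa$. Since $F_0(u)\sim cu^{1/\alpha}$ and $\kappa^{1/\alpha}\le C/M$, we obtain
\begin{equation}\label{e:irr}
|F(\beta,\fh_M+u)-F_0(u)|\le C\eta F_0(u)+C_\eta/M.
\end{equation}
This extends to $u<0$ by monotonicity, and to $u>u_0$ by \eqref{e:trivial} when $\beta$ is small. Hence $\cR_{C\eta}(\beta)\le C_\eta/M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trivial}]
Take $M=N$ and $h_N=\fh_N(\beta_N)$. By Lemma~\ref{lem:good}, $\bP(\cG_N(N,\eta_N))\to1$ for some $\eta_N\to0$. On this event, $\fE^\psi|e^\Theta-1|\le C\eta_N$ by \eqref{e:Theta-bound} and Lemma~\ref{lem:sigma}(3). Thus $Z(0,N)=1+O(\eta_N)$, and up to the passage across $N$ the polymer measure is within $O(\eta_N)$ of $\fP^\psi$ in total variation. We may replace $p(n,\cdot)$ by $K$ for $n\ge N$. Then $p/K\to1$ uniformly, and Lemma~\ref{lem:invariance} with $q\equiv1$ concludes.
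\end{proof}

\section{On the regime \texorpdfstring{$\alpha+H>1$}{alpha+H>1}}\label{sec:rel}

Throughout this section $\theta>0$, and $b_0>0$ is a sufficiently small constant.

\subsection{Convergence of the corrector}
Here $(\beta,M)$ runs along a sequence with $M\to\infty$ and $c_*\beta M^\theta\to b\in(0,b_0]$. Put $\cX:=L^2(\bP;L^{1/H}(\R))$ and
\[
\psi_M(t):=\psi(\lfloor Mt\rfloor),\qquad\bar\nu_M(t):=\frac{\nu_{\lfloor Mt\rfloor}}{c_\varphi},\qquad J_Mf:=\frac{M^{1-H}}{\sqrt{c_\gamma}}\sum_n\Big(\int_{n/M}^{(n+1)/M}f\Big)e_n .
\]
We first couple all the environments to the same noise $\xi$.

\begin{lemma}\label{lem:coupling}
We have $\|J_Mf\|_\cH\le C\|f\|_{1/H}$. The vectors $e_n$ can be chosen, depending on $M$, so that
\begin{equation}\label{e:coupling}
J_Mf\to f\quad\text{in }\cH,\qquad\text{for all }f\in L^{1/H}(\R).
\end{equation}
If \eqref{e:coupling} holds, then $J_M(\bar\nu_Mf)\to f$ in $L^2(\bP;\cH)$ for all $f\in\cX$.
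\end{lemma}
\begin{proof}
The quadratic form $\|J_Mf\|_\cH^2$ has kernel $c_\gamma^{-1}M^{2-2H}\gamma(\lfloor Ms\rfloor-\lfloor Mt\rfloor)$. This kernel is bounded by $C|s-t|^{2H-2}$ and converges to $|s-t|^{2H-2}$. The first claim follows, and $\langle J_Mf,J_Mf'\rangle_\cH\to\langle f,f'\rangle_\cH$.

Take $f_1,f_2,\dots$ orthonormal in $\cH$, with span dense in $L^{1/H}$. Let $k_M\to\infty$ slowly. The Gram--Schmidt procedure applied to $(J_Mf_i)_{i\le k_M}$ gives orthonormal vectors $f_i^M$ with $f_i^M-J_Mf_i\to0$ for each $i$. Apply to all $e_n$ a unitary map of $\cH$ that sends $f_i^M$ to $f_i$ for $i\le k_M$. Then \eqref{e:coupling} holds.

For the last claim, boundedness and density reduce us to a deterministic indicator $f=\1_{[x,y]}$. The variables $\nu_n-\varphi'(\zeta_n)$ are stationary and bounded, and they tend to $0$ in probability. So we may replace $\nu_n$ by $\varphi'(\zeta_n)$. After this replacement,
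\[
\E\|J_M((\bar\nu_M-1)f)\|_\cH^2\le C\iint_{[x,y]^2}|s-t|^{2H-2}\big|\mathrm{Cov}\big(\varphi'(\zeta_{\lfloor Ms\rfloor}),\varphi'(\zeta_{\lfloor Mt\rfloor})\big)\big|\dd s\dd t .
\]
By the Hermite expansion, the covariance at distance $n$ is at most $C|\gamma(n)|$. The integral therefore tends to $0$.
\end{proof}

\begin{proposition}\label{prop:psi}
Assume \eqref{e:coupling}. There is a continuous process $\Psi$, a functional of $\xi$ determined by $(\alpha,H,\delta,b)$, such that $\psi_M(t)\to\Psi(t)$ in $L^2(\bP)$, locally uniformly in $t$. Moreover, $\psi_M\to\Psi$ in probability for the topology of locally uniform convergence.
\end{proposition}
\begin{proof}
\emph{Step 1: the rescaled kernels.} Let $\mu_M$ be the measure with mass $K(r)/\kappa$ at $r/M$, for $r\le M$. Let $\pi_M$ be the probability measure with mass $\kappa G(j)$ at $j/M$, and let $g_M(t):=\kappa MG(\lfloor Mt\rfloor)$. Write $\pi_{M,r}:=\pi_M(\cdot-r)-\pi_M$. For $r\in M^{-1}\bN$, Lemma~\ref{lem:Green} reads
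\begin{equation}\label{e:kernels}
\|\pi_{M,r}\|_{\rm TV}\le Cr^\alpha,\qquad\|g_M\|_{1/H}\le C,\qquad\|g_M(\cdot-r)-g_M\|_{1/H}\le Cr^\theta.
\end{equation}
For arbitrary $r>0$, the last bound holds with $(r+1/M)^\theta$ in place of $r^\theta$.

On each interval $[\e,1]$, the measures $\mu_M$ converge weakly to $\mu_\infty:=\mu|_{(0,1]}$. Also
\begin{equation}\label{e:small}
\int_{(0,\e]}r^{\alpha+v}\mu_M(\dd r)\le C_v\e^v\qquad(v>0).
\end{equation}
Hence the Laplace transform $(1+\int(1-e^{-\lambda r})\mu_M(\dd r))^{-1}$ of $\pi_M$ converges, and $\pi_M$ converges weakly to a probability measure $\pi_\infty$.

Let $\varrho_\e$ be a smooth mollifier. Then $g_M*\varrho_\e\to\pi_\infty*\varrho_\e$ in $L^{1/H}$, while $\|g_M-g_M*\varrho_\e\|_{1/H}\le C(\e+1/M)^\theta$. So $g_M$ converges in $L^{1/H}$ to the density $g_\infty$ of $\pi_\infty$. In the limit, \eqref{e:kernels} holds for $M=\infty$ and all $r>0$.

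\emph{Step 2: a contraction.} Let $M\le\infty$. We consider random fields $\chi$ on $\R$, constant on the cells $[n/M,(n+1)/M)$ if $M<\infty$, with the complete norm
\[
\|\chi\|_{(M)}:=\sup_t\|\chi(t)\|_{L^2(\bP)}+\sup_{t,r}r^{-\theta}\|\nabla_r\chi(t)\|_{L^2(\bP)},
\]
where $r>0$ runs over the support of $\mu_M$. Define
\[
a_r^\chi(t):=\exp\big([\nabla_r\chi(t)]_{\delta r^{\theta/2}}\big),\qquad S_M^\chi f:=\int\pi_{M,r}*\big((a^\chi_r-1)f\big)\,\mu_M(\dd r).
\]
By \eqref{e:kernels} and \eqref{e:small}, $|S^\chi_Mf|\le B_M*|f|$ for a deterministic measure $B_M$ of mass at most $C\delta\le\frac12$. Thus $|(I-S_M^\chi)^{-1}f|\le R_M*|f|$, where $R_M:=\sum_jB_M^{*j}$ has mass at most $2$. With $\mathcal I$ from \eqref{e:I}, put
\[
\Phi_M\chi(t):=b_M\,\mathcal I\Big[J_M\Big(\bar\nu_M\,(I-S_M^\chi)^{-1}g_M(\cdot-t_M)\Big)\Big],
\]
where $t_M:=\lfloor Mt\rfloor/M$ and $b_M:=c_\varphi\sqrt{c_\gamma}\,\beta M^{H-1}/\kappa$. Note that $b_M\to b$. For $M=\infty$ we take $b_\infty=b$, $t_\infty=t$, $\bar\nu_\infty=1$ and $J_\infty f=f$. Equations \eqref{e:Dpsi} and \eqref{e:rows}, together with $\E[\psi(n)]=0$, say exactly that
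\[
\psi_M=\Phi_M\psi_M .
\]

By \eqref{e:kernels}, $\|\Phi_M\chi\|_{(M)}\le Cb_M$ for every $\chi$. For deterministic $f$, the resolvent identity gives the pointwise bound
\[
\big|(I-S_M^\chi)^{-1}f-(I-S_M^{\chi'})^{-1}f\big|\le2\int R_M*|\pi_{M,r}|*\Big(|\nabla_r(\chi-\chi')|\cdot(R_M*|f|)\Big)\mu_M(\dd r).
\]
Since $1/H\le2$, Minkowski's inequality gives $\|k\|_\cX\le\big\|\,\|k(\cdot)\|_{L^2(\bP)}\big\|_{1/H}$ for every random function $k$. The function $R_M*|f|$ is deterministic. Hence the $\cX$-norm of the last display is at most
\[
C\|f\|_{1/H}\|\chi-\chi'\|_{(M)}\int r^{\alpha+\theta}\mu_M(\dd r)\le C\|f\|_{1/H}\|\chi-\chi'\|_{(M)}.
\]
We apply this to $f=g_M(\cdot-t_M)$ and to $f=g_M(\cdot-t_M-r)-g_M(\cdot-t_M)$, and obtain
\[
\|\Phi_M\chi-\Phi_M\chi'\|_{(M)}\le Cb_M\|\chi-\chi'\|_{(M)}.
\]
If $b_0$ is small, then $Cb_M\le\frac12$ for large $M$ and for $M=\infty$. Let $\Psi$ be the fixed point of $\Phi_\infty$. Then $\Phi_M^i0$ is within $C2^{-i}$ of $\psi_M$, and $\Phi_\infty^i0$ is within $C2^{-i}$ of $\Psi$.

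\emph{Step 3: convergence of the iterates.} Suppose that $\chi_M(t)\to\chi(t)$ in $L^2(\bP)$, locally uniformly in $t$, and that $\|\chi\|_{(\infty)}<\infty$. We claim that $\Phi_M\chi_M\to\Phi_\infty\chi$ in the same sense.

We first check that $S_M^{\chi_M}f\to S_\infty^\chi f$ in $\cX$ for all $f\in\cX$. The operators have norm at most $\frac12$, so we may assume $|f|\le L\1_{[-L,L]}$ for some $L$. By \eqref{e:small}, the values $r\le\e$ contribute at most $C\e^{\theta/2}\|f\|_\cX$. For $r\in[\e,1]$, we have $\|(a_r^{\chi_M}-a_r^\chi)f\|_\cX\to0$ uniformly. The map $r\mapsto(a_r^\chi-1)f$ is continuous from $[\e,1]$ to $\cX$, so its range is compact. Translations are strongly continuous on $\cX$, so convolution with $\pi_M$ converges to convolution with $\pi_\infty$ uniformly on this range. The weak convergence of $\mu_M$ on $[\e,1]$ now gives $S_M^{\chi_M}f\to S_\infty^\chi f$.

Summing the Neumann series and using Step 1 and Lemma~\ref{lem:coupling}, we get $\Phi_M\chi_M(t)\to\Phi_\infty\chi(t)$ for each $t$. The convergence is locally uniform, because $\|\Phi_M\chi_M(t)-\Phi_M\chi_M(t')\|_{L^2(\bP)}\le C(|t-t'|+1/M)^\theta$. This proves the claim.

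By induction, $\Phi_M^i0\to\Phi_\infty^i0$ for every $i$. Together with Step 2, this gives the convergence of $\psi_M$ in $L^2(\bP)$. By \eqref{e:Holder} and stationarity, the processes $\psi_M$ are tight with continuous limit points, and the remaining assertions follow.
\end{proof}

\subsection{Convergence of the partition function and the polymer measure}
We use for now the centering
\[
h^\circ(\beta):=\fh_{M_\beta}(\beta),\qquad M_\beta:=\big\lfloor(b_0/(c_*\beta))^{1/\theta}\big\rfloor .
\]

\begin{proposition}\label{prop:Z}
Let $N\to\infty$ with $c_*\beta N^\theta\to\hat\beta>0$ and $(h-h^\circ(\beta))/\kappa_N\to\hat h$. Then $(Z^{\omega,h}_{N,\beta},\mathbf Q^{\omega,h}_{N,\beta})$ converges in distribution, and the limit law is determined by $(\alpha,H,\delta,b_0,\hat\beta,\hat h)$. The limit $\cZ^\circ(\hat\beta,\hat h)$ of the partition function lies in $(0,\infty)$, and it tends to $\infty$ in probability as $\hat h\to\infty$.
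\end{proposition}
\begin{proof}
Choose the $e_n$ so that $J_Nf\to f$. Let $\cM(n')$ be the finite measure on $D[0,\infty)$ obtained from the weights of the paths from $0$ across $n'$, through the map $y\mapsto(y_{\lfloor\cdot/\kappa_N\rfloor\wedge\sigma}\wedge n')/N$. Thus $\cM(N)=Z^{\omega,h}_{N,\beta}\,\mathbf Q^{\omega,h}_{N,\beta}$. Let $d$ be the Prokhorov distance on finite measures, which is complete. We show that $\cM(N)$ converges in probability.

\emph{Step 1: convergence on the good event.} Fix $k\in\bN$ and let $M=M^{(k)}:=\lfloor M_\beta/k\rfloor$. Then $M/N\to\lambda:=(b_0/\hat\beta)^{1/\theta}/k$. The map $U_\lambda f:=\lambda^{-H}f(\cdot/\lambda)$ is an isometry of both $L^{1/H}$ and $\cH$, and $J_M=J_NU_{M/N}$. So $J_Mf\to U_\lambda f$, and Proposition~\ref{prop:psi} applies with the noise $\xi\circ U_\lambda$.

Fix $t>0$, let $n'=\lfloor tN\rfloor$, and consider a field $\fh_M+u$ with $u/\kappa_N\to x$. Pass to a subsequence along which, almost surely, $\psi_M\to\Psi$ locally uniformly and $\max_{0\le n<n'}|W_n|\to0$. Fix such a realization. We have $|Q(n)-1|\le2\sum_{r\le M}K(r)\delta_r\to0$. Lemma~\ref{lem:invariance} therefore applies with $q(\cdot,r)=a_r^\Psi$ for $r\le1$, and the rescaled chain converges to a process $\cY$.

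Let $\bar\sigma\in(0,\infty)$ be the passage time of $\cY$ across $t/\lambda$. By the path properties in Lemma~\ref{lem:invariance}, the passage time, the position at that time and the jumps larger than $1$ up to that time are almost surely continuous functionals at $\cY$. Hence, jointly with the path, $u\sigma+\Theta$ converges in law to
\[
x\lambda^\alpha\bar\sigma+\int_0^{\bar\sigma}\Psi(\cY_s)\dd s+\Psi(0)-\Psi(\cY_{\bar\sigma})+\sum_{s\le\bar\sigma}\big(\Psi(\cY_s)-\Psi(\cY_{s-})\big)\1_{\{\cY_s-\cY_{s-}>1\}}.
\]
For our realization, $|u\sigma+\Theta|$ is at most a constant times $1+\kappa_M\sigma$. So the exponentials are uniformly integrable, by Lemma~\ref{lem:sigma}(3). By Proposition~\ref{prop:Doob}, there is a random finite measure $\cM_k(t,x)$ such that
\begin{equation}\label{e:on-good}
d\big(\cM(n'),\cM_k(t,x)\big)\,\1_{\cG_M(n',1/10)}\longrightarrow0\qquad\text{in probability}.
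\end{equation}
Its mass $\cZ_k(t,x)$ is positive and strictly increasing in $x$, and it tends to $\infty$ as $x\to\infty$.

\emph{Step 2: matching the scales.} By Lemma~\ref{lem:local}(2), the sequence $(h^\circ-\fh_{M^{(k)}})/\kappa_N$ is bounded. Let $x$ be a limit point, and take $t=\lambda$. If $b_0$ is small, the events $\cG_{M^{(1)}}(n',\frac1{10})$ and $\cG_{M^{(k)}}(n',\frac1{10})$ both have probability at least $\frac56$ for large $N$. We apply \eqref{e:on-good} at both scales to the same field $h^\circ$, and find
\[
\bP\big(\cZ_k(t,x)=\cZ_1(t,0)\big)\ge\tfrac23 .
\]
By strict monotonicity, at most one $x$ has this property. So the sequence converges to a number $x_k$, which is determined by $(\alpha,H,\delta,b_0,\hat\beta)$.

\emph{Step 3: conclusion.} Take $t=1$. By Lemma~\ref{lem:good}, we have $d(\cM(N),\cM_k(1,\hat h+x_k))\to0$ in probability outside an event of probability at most $\e_k:=C_{\hat\beta}\,k\exp(-ck^{2\theta})$. Since $\e_k\to0$, the sequence $\cM(N)$ is Cauchy in probability. Its limit equals $\cM_k(1,\hat h+x_k)$ with probability at least $1-\e_k$. All the assertions follow.
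\end{proof}

\subsection{A finite-size estimate}
The usual finite-volume approximation of $NF$ has an error $\log N$, which diverges in our scaling. A Harnack-type argument removes this divergence.

\begin{proposition}\label{prop:finite}
Let $M\to\infty$ with $\beta M^\theta\le C_0$ and $|h-h^\circ(\beta)|\le C_0\kappa_M$. There is $C=C(C_0)$ such that the following holds for each integer $T\ge2$, with $N=TM$, when $M$ is large. If $X$ is any of $\log Z(0,N)$, $\log A_N$ and $\log Z_N^*$, then
\[
|\E X-NF(\beta,h)|\le C\log T,\qquad\E[X^2]\le CT^3 .
\]
\end{proposition}
\begin{proof}
Let $\eta$ be a small constant. By Lemma~\ref{lem:local}(2), there is $\e=\e(C_0)\in(0,1)$ such that $|h-\fh_m|\le\eta\kappa_m$ for all $m\le\e M$. We claim that for such $m$, on $\cG_m(N,\eta)$,
\begin{equation}\label{e:Harnack}
Z_N^*\le2^{N/m+1},\qquad\min\{Z(0,N),A_N\}\ge c\,(m/N)^{1+\alpha}Z_N^* .
\end{equation}
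The first bound follows from Lemma~\ref{lem:local}(1), by cutting $[0,N)$ into intervals of length at most $m$.

For the second, write $z(n):=Z(n,N)$ and $v(n):=\sum_{n\le k<N}Z^{\rm c}(n,k)$. Let $E_{n'}(n,k)$ be the total weight of the paths from $n$ across $n'$ that end at $k$. Then $z(n)=\sum_kE_{n'}(n,k)z(k)$ for $n<n'\le N$. By Lemma~\ref{lem:local}(1), for $n+m\le N$ and $k\ge n+m$,
\begin{equation}\label{e:exit}
E_{n+m}(n,k)=\sum_{n\le j<n+m}Z^{\rm c}(n,j)K(k-j)\ge cm^\alpha(k-n)^{-1-\alpha}.
\end{equation}

We next find an interval $I\subset[m,N+m)$ of length $m$ with
\begin{equation}\label{e:average}
\sum_{k\in I}z(k)\ge\tfrac12mZ_N^* .
\end{equation}
Let $z(n^*)=Z_N^*$. If $n^*\ge N-m$, then $Z_N^*\le2$ and we take $I=[N,N+m)$. Otherwise we take $I=[n^*+m,n^*+2m)$. Lemma~\ref{lem:local}(1) and \eqref{e:exit} give
\[
Z_N^*=\sum_kE_{n^*+m}(n^*,k)z(k)\le(1+C\eta)Z_N^*-\frac cm\sum_{k\in I}\big(Z_N^*-z(k)\big),
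\]
which is \eqref{e:average} for small $\eta$. Now \eqref{e:exit} with $n=0$ gives the bound on $Z(0,N)$ in \eqref{e:Harnack}.

To treat $A_N$, let $n<n':=N-m$. Then $z(n)\le2\sum_kE_{n'}(n,k)$. For $n'\le k\le N-m/2$ we have $v(k)\ge cm^\alpha$, and $\sum_kE_{n'}(n,k)v(k)\le v(n)$. The values $k>N-m/2$ require a last jump larger than $m/2$, so their total weight is at most $Cm^{-\alpha}v(n)$. Therefore
\[
z(n)\le2+Cm^{-\alpha}v(n)\qquad\text{for all }n\ge0.
\]
We sum this over $I$, and use \eqref{e:average} and the bound $\sum_nv(n)\ge cm^{1+\alpha}$ from Lemma~\ref{lem:local}(1). This gives $mZ_N^*\le Cm^{-\alpha}\sum_nv(n)$, and \eqref{e:Harnack} is proved.

Now let $m$ be the largest power of two with $m\le\e M$ for which $\cG_m(N,\eta)$ holds. By Lemma~\ref{lem:good} at scale $1$, such an $m$ exists outside an event of probability at most $CN\exp(-cM^{2\theta})$. By \eqref{e:crude}, that event contributes $o(1)$ to $\E[X^2]$. On its complement, Lemma~\ref{lem:good} gives
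\[
\E\big[(M/m)^2\big]\le C+CT\sum_{j\ge0}8^j\exp(-c4^{j\theta})\le CT .
\]
By \eqref{e:Harnack} and \eqref{e:crude}, we have $|X|\le CN/m$, and the three choices of $X$ differ by at most $C\log(N/m)$. The first fact gives $\E[X^2]\le CT^3$. By the second fact and Jensen's inequality, the three expectations differ by at most $C\log T$. Lemma~\ref{lem:blocks}(1) completes the proof.
\end{proof}

\subsection{The free energy and the proofs of the main theorems}\label{sec:free}
Above the critical window, the disorder has no effect to leading order.

\begin{lemma}\label{lem:above}
If $\beta\to0$, $u\to0$ and $u\beta^{-\alpha/\theta}\to\infty$, then $F(\beta,h^\circ(\beta)+u)/F_0(u)\to1$.
\end{lemma}
\begin{proof}
Let $M=\lfloor u^{-1/\alpha}\rfloor$. Then $\beta M^\theta\to0$, and both $\kappa_M/u$ and $MF_0(u)$ have positive limits. By Lemma~\ref{lem:local}(2), $h^\circ-\fh_M=o(u)$. Fix $\eta$ and $T$. The probability of $\cG_M(TM,\eta)$ tends to $1$. On this event, Proposition~\ref{prop:Doob} and Lemma~\ref{lem:sigma}(2) give
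\[
|\log Z(0,TM)-TMF_0(u)|\le C\eta T+C_\eta .
\]
By Proposition~\ref{prop:finite},
\[
\limsup M\big|F(\beta,h^\circ+u)-F_0(u)\big|\le C\eta+(C_\eta+C\log T)/T .
\]
Let $T\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
\emph{Step 1: convergence with the centering $h^\circ$.} Take $(N,\beta,h)$ as in Proposition~\ref{prop:Z}. That proposition also applies at the length $TN$, and $\log Z(0,TN)$ is bounded in $L^2(\bP)$ by Proposition~\ref{prop:finite}. So $T^{-1}\E\log Z(0,TN)$ converges. For large $N$ it is within $CT^{-1}\log T$ of $NF(\beta,h)$. Hence
\[
NF(\beta,h)\longrightarrow\cF^\circ(\hat\beta,\hat h):=\lim_{T\to\infty}\frac1T\,\E\log\cZ^\circ(\hat\beta T^\theta,\hat hT^\alpha).
\]
The limit is finite, convex and non-decreasing in $\hat h$. By \eqref{e:F0}, $NF_0(\hat h\kappa_N)\to(\hat h/\Gamma(1-\alpha))^{1/\alpha}$ for $\hat h>0$. Lemma~\ref{lem:above} then gives the stated asymptotics as $\hat h\to\infty$.

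We now let $\hat h\to-\infty$. Fix $T$ and a small $\lambda>0$, and put $m=\lfloor\lambda N\rfloor$. By Lemma~\ref{lem:sigma}(1), there is a constant $s$ such that $\fE^\psi[e^{-s\kappa_m\sigma}]\le e^{-2/5}$ for the crossing of any interval of length $m$. If $\hat h$ is negative enough, then $h\le\fh_m-(s+1)\kappa_m$ by Lemma~\ref{lem:local}(2). On $\cG_m(TN,\frac1{10})$, Proposition~\ref{prop:Doob} then gives $Z(n,n+m)\le1$, and $Z(n,n')\le2$ for $n'-n\le m$. By backward induction on the starting point, $Z^*_{TN}\le2$ on this event. On its complement, we bound $\log Z^*_{TN}$ by its value at $\hat h=0$, whose second moment is at most $CT^3$. The probability of the complement tends to $0$ with $\lambda$. Lemma~\ref{lem:blocks}(1) gives $T\cF^\circ(\hat\beta,-\infty)\le\log2$, so $\cF^\circ(\hat\beta,-\infty)=0$.

\emph{Step 2: universality.} By Step 1 and convexity, the equation $\cF^\circ(1,x)=1$ has a unique solution $x_*$. The definition of $h_*$ then gives
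\begin{equation}\label{e:centering}
\frac{h_*(\beta)-h^\circ(\beta)}{\kappa_N}\longrightarrow x_*\hat\beta^{\alpha/\theta}.
\end{equation}
So all the limits exist with the centering $h_*$. With this centering they cannot depend on $(\delta,b_0)$, which no longer appear in the statement. Given two models with the same $(\alpha,H)$, we may use the same small $\delta$ and $b_0$ for both. Their limits therefore coincide.

\emph{Step 3: non-triviality.} By Step 2 we may assume $\varphi(x)=x$ and $\gamma(n)=(1+|n|)^{2H-2}$, which is a covariance by P\'olya's criterion. Tilt $\bP$ by a density proportional to $\exp\{y\sum_{0\le n<L}\zeta_n\}$, with $y>0$. This shifts each of $\zeta_0,\dots,\zeta_{L-1}$ upward by at least $cyL^{2H-1}$, and the second moment of the density is at most $\exp(Cy^2L^{2H})$. Take $L=TN$ and $y=Cs\kappa_N\beta^{-1}L^{1-2H}$, with $s>0$. If $X(h)$ is a non-decreasing function of $(\beta\omega_n+h)_{0\le n<L}$, the Cauchy--Schwarz inequality gives
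\begin{equation}\label{e:tilt}
\bP\big(X(h)\ge x\big)\ge\bP\big(X(h+s\kappa_N)\ge x\big)^2\exp\big(-Cs^2\hat\beta^{-2}T^{2-2H}\big).
\end{equation}
Take first $T=1$ and $X=Z(0,N)$. Since $\cZ\to\infty$ as $\hat h\to\infty$, we see that the law of $\cZ$ has unbounded support.

Next choose $s$ with $\cF(\hat\beta,\hat h+s)\ge3$, and take $X=\log A_{TN}$. At the field $h+s\kappa_N$, Proposition~\ref{prop:finite} gives $\E X\ge2T$ and $\E[X^2]\le CT^3$, for large $T$ and then large $N$. Hence $\bP(X\ge T)\ge c/T$ at that field. By \eqref{e:tilt}, at the field $h$,
\[
\bP(X\ge T)\ge p:=cT^{-2}\exp(-CT^{2-2H}).
\]
Here $c$ and $C$ depend on $\hat\beta,\hat h,s$ but not on $T$. Since $2-2H<1$, Lemma~\ref{lem:blocks}(2) applies when $T$ is large. It gives $\cF(\hat\beta,\hat h)\ge p/T>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WH}(1)]
By Lemma~\ref{lem:above}, there are $u_0,C_\eta>0$ such that $|F(\beta,h^\circ+u)-F_0(u)|\le\eta F_0(u)$ for $C_\eta\beta^{\alpha/\theta}\le u\le u_0$ and small $\beta$. By \eqref{e:trivial}, this extends to $u>u_0$. For $u\le C_\eta\beta^{\alpha/\theta}$, both free energies are $O(\beta^{1/\theta})$ by monotonicity. This proves the upper bound.

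Suppose that $\cR_\eta(\beta)=o(\beta^{1/\theta})$ along a sequence, with shifts $h=h(\beta)$. Taking $u=0$ in Definition~\ref{def:R} gives $F(\beta,h)=o(\beta^{1/\theta})$. Since $\cF>0$, this forces $(h_*-h)\beta^{-\alpha/\theta}\to\infty$. Taking $u=h_*-h$ then gives
\[
(c_*\beta)^{1/\theta}=F(\beta,h_*)\ge(1-\eta)F_0(h_*-h)-o(\beta^{1/\theta}).
\]
The right-hand side divided by $\beta^{1/\theta}$ tends to infinity, which is a contradiction.
\end{proof}

\subsection{The shift and the line \texorpdfstring{$\alpha+2H=2$}{alpha+2H=2}}\label{sec:shift}

\begin{proof}[Proof of Proposition~\ref{prop:shift}]
Take $M=M_\beta$, so that $\kappa\sim c\beta^{\alpha/\theta}$. Note that $\alpha+2H-2=2\theta-\alpha$. By \eqref{e:centering}, it suffices to prove both claims for $h^\circ$. Since $|h^\circ|\le C\beta$, we have
\begin{equation}\label{e:EV}
\E[V_0]=h^\circ-\tfrac12(h^\circ)^2-\tfrac12\beta^2\E[\omega_0^2]+O(\beta^3).
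\end{equation}

Let $2\theta>\alpha$. Then $\beta^2=o(\kappa)$. Divided by $\kappa$, the sum in \eqref{e:mean} is an integral against $\mu_M(\dd r)$. The integrand is at most $Cr^{2\theta}$, and it converges uniformly to a continuous function by Proposition~\ref{prop:psi}. By \eqref{e:small} the integral converges, and so does $h^\circ/\kappa$.

Let $2\theta<\alpha$, and put $\chi(n):=\sum_jG(j)\omega_{n+j}$. Fix $r$. By Young's inequality, Lemma~\ref{lem:Green} and dominated convergence,
\[
\|SG_r\|_{1/H}\le Cr^\alpha\sum_{r'\le M}K(r')\delta_{r'}(r')^\theta\longrightarrow0 .
\]
Also $\nu_0-\varphi'(\zeta_0)\to0$ in $L^2(\bP)$. So \eqref{e:Dpsi}, \eqref{e:rows} and the Poincar\'e inequality give $\nabla_r\psi(0)=\beta\nabla_r\chi(0)+o(\beta)$ in $L^2(\bP)$. Moreover, $\nabla_r\psi(0)/\beta$ is uniformly sub-Gaussian, $\beta/\delta_r\to0$, and $\sum_rK(r)r^{2\theta}<\infty$. Hence, up to $o(\beta^2)$, the sum in \eqref{e:mean} equals
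\[
\frac{\beta^2}2\sum_{r\le M}K(r)\E\big[(\nabla_r\chi(0))^2\big]=\beta^2\Big(\E[\chi(0)\omega_0]-\kappa\,\E[\chi(0)^2]\Big).
\]
Here we used stationarity and the identity $\chi(0)-\sum_{r\le M}K(r)\chi(r)=\omega_0$. We have $\kappa\,\E[\chi(0)^2]\le CM^{2\theta-\alpha}\to0$, and $G(j)\uparrow\fP(j\in\tau)$ as $M\to\infty$. The series in \eqref{e:shift} converges absolutely, since $\sum_{j\le n}\fP(j\in\tau)\le Cn^\alpha$ and $|\E[\omega_0\omega_j]|\le C|\gamma(j)|$. Comparing with \eqref{e:EV}, we obtain \eqref{e:shift} with an additive error $o(\beta^2)$.

It remains to see that the series is positive. With $\hat K_M(x):=\sum_{r\le M}K(r)e^{irx}$, we have
\[
\sum_{j\in\bZ}G(|j|)e^{ijx}=\frac{1-|\hat K_M(x)|^2}{|1-\hat K_M(x)|^2}\ge\frac{1-|\hat K_M(x)|^2}4 .
\]
The right-hand side has a positive limit for $x\notin2\pi\bZ$. We conclude by integrating against the spectral measure of $\omega$, which is nonzero and has no atom at $0$.
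\end{proof}

\appendix
\section{Miscellaneous results}\label{sec:app}

\begin{lemma}\label{lem:Green}
Uniformly in $M,r\ge1$, we have $\|G_r\|_1\le Cr^\alpha$. If $\theta\ge0$, then also $\|G\|_{1/H}\le Cs_M$ and $\|G_r\|_{1/H}\le Cs_r$.
\end{lemma}
\begin{proof}
We have $G=\int_0^\infty e^{-\kappa t}p_t\,\dd t$, where $p_t$ is the law at time $t$ of the compound Poisson process with jump intensities $K\1_{[1,M]}$. For $2\le2^j\le M$, these intensities dominate $c2^{-j\alpha}$ times the uniform law on $(2^{j-1},2^j]$. We split off these components as independent streams of jumps, said to be of type $j$. Let $j_t$ be the largest type that has occurred by time $t$, with $j_t=0$ if there is none. Then
\[
\int_0^\infty e^{-\kappa t}\,\fP(j_t=j)\,\dd t\le C2^{j\alpha}.
\]
Indeed, on $\{j_t=j\}$ no jump of type $j+1$ has occurred, and for the largest $j$ we use $1/\kappa\le CM^\alpha$.

Given $j_t=j$, the position is the sum of a uniform variable on $\ell=\lceil2^{j-1}\rceil$ consecutive integers and an independent variable. Let $b\in\{H,1\}$. In $\ell^{1/b}$, that uniform law has norm $\ell^{b-1}$, and its difference with its translate by $r$ has norm $\ell^{-1}(2(r\wedge\ell))^b$. Therefore
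\[
\|G\|_{1/H}\le C\sum_{2^j\le M}2^{j\theta},\qquad\|G_r\|_{1/b}\le C\sum_{j\ge0}2^{j(\alpha-1)}(r\wedge2^j)^b .
\]
Summing these series gives the result.
\end{proof}

Let $\Lambda(\lambda):=\sum_rK(r)(1-e^{-\lambda r})$. We recall from \cite[Chapter 2]{Gia07} that
\begin{equation}\label{e:F0}
\Lambda(F_0(u))=1-e^{-u}\quad(u\ge0),\qquad\Lambda(\lambda)\sim\frac{c_K\Gamma(1-\alpha)}\alpha\lambda^\alpha\quad(\lambda\downarrow0).
\end{equation}

\begin{lemma}\label{lem:sigma}
Let $\eta\in(0,\frac1{10}]$ and $\ell\in\bN$. Let $Y$ be a Markov chain started at $n$ whose jump probabilities from the sites of $[n,n+\ell)$ lie between $e^{-4\eta}K$ and $e^{4\eta}K$. Let $\sigma:=\min\{i:Y_i\ge n+\ell\}$.
\begin{enumerate}
\item $\fP(\sigma\le i)\le Ci\ell^{-\alpha}$ for $i\ge0$.
\item There is $u_\eta>0$ such that, for $0\le u\le u_\eta$,
\[
e^{(1-C\eta)F_0(u)\ell}\le\fE[e^{u\sigma}]\le C_\eta e^{(1+C\eta)F_0(u)\ell}.
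\]
\item $\fE[e^{u\sigma}]\le C\exp(Cu^{1/\alpha}\ell)$ for all $u\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A jump truncated at $\ell$ has conditional mean at most $C\ell^{1-\alpha}$. Markov's inequality gives the claim.

(2) For small $u>0$, define $\lambda_\pm$ by
\[
e^{4\eta}\Lambda(\lambda_-)=1-e^{-u},\qquad e^{-4\eta}\Lambda(\lambda_+)=1-e^{-(1+\eta)u}.
\]
By \eqref{e:F0}, $|\lambda_\pm/F_0(u)-1|\le C\eta$ for $u\le u_\eta$. Up to the bounded time $\sigma$, the process $e^{ui-\lambda_-(Y_i-n)}$ is a submartingale. This gives $\fE[e^{u\sigma}]\ge e^{\lambda_-\ell}$. Likewise $e^{(1+\eta)ui-\lambda_+(Y_i-n)}$ is a supermartingale, so $\fP(\sigma>i)\le e^{\lambda_+\ell-(1+\eta)ui}$. Hence
\[
\fE[e^{u\sigma}]=1+(e^u-1)\sum_{i\ge0}e^{ui}\fP(\sigma>i)\le C_\eta e^{\lambda_+\ell}.
\]

(3) For $u\le u_{1/10}$ we use (2) with $\eta=\frac1{10}$. For larger $u$ we use $\sigma\le\ell$.
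\end{proof}

The uniqueness proof in the last lemma is the classical perturbation argument for martingale problems; see for instance \cite{Bas88}.

\begin{lemma}\label{lem:invariance}
Let $q:[0,\infty)\times(0,\infty)\to[\frac12,2]$ be continuous for $r\le1$ and equal to $1$ for $r>1$. Assume either that $q\equiv1$, or that $\theta>0$ and $|q(t,r)-1|\le2\delta r^{\theta/2}$ with $\delta$ small enough, depending on $(\alpha,H)$. Consider chains $Y$ started at $0$, with jump probabilities $p_M(n,r)\le2K(r)$ such that
\[
\sup_{0\le n\le LM,\ r\ge1}\Big|\frac{p_M(n,r)}{K(r)}-q\Big(\frac nM,\frac rM\Big)\Big|\longrightarrow0\qquad\text{for every }L.
\]
Then $Y_{\lfloor\cdot/\kappa_M\rfloor}/M$ converges in law in $D[0,\infty)$ to a process $\cY$ whose law is determined by $q$ and $\alpha$. For each fixed $t$, almost surely, $\cY$ increases strictly to infinity, has no jump of size $1$, and has no jump with $\cY_{s-}=t$.
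\end{lemma}
\begin{proof}
For $j\ge1$ and any stopping time $i$, we have $\fE[((Y_{i+j}-Y_i)/M)\wedge L]\le Cj\kappa_ML^{1-\alpha}$ for $L\ge1$. This gives compact containment and Aldous' criterion, hence tightness. For $f\in C_b^2$, the rescaled discrete generators converge boundedly and locally uniformly to the continuous function
\[
\mathcal Lf(t):=\int_0^\infty\nabla_rf(t)\,q(t,r)\,\mu(\dd r).
\]
So every limit point solves the martingale problem for $\mathcal L$.

Let $R_\lambda$ be the resolvent of the stable subordinator. Its density at time $1$ has bounded variation. By scaling,
\[
\|\nabla_rR_\lambda f\|_\infty\le C\|f\|_\infty\int_0^\infty(1\wedge rs^{-1/\alpha})\dd s\le Cr^\alpha\|f\|_\infty .
\]
Thus $T_\lambda f:=\int_0^1(q(\cdot,r)-1)\nabla_rR_\lambda f\,\mu(\dd r)$ is given by a signed kernel of total variation at most $\frac12$, for all $\lambda>0$. Take any solution of the martingale problem, and put $\mathfrak m(f):=\fE\int_0^\infty e^{-\lambda s}f(\cY_s)\dd s$. Testing with $R_\lambda f$ gives
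\[
\mathfrak m(f-T_\lambda f)=\fE[R_\lambda f(\cY_0)]
\]
for $f\in C_b^2$, and hence for all bounded measurable $f$. Since $I-T_\lambda$ is invertible, the initial law determines $\mathfrak m$ for every $\lambda$, and so it determines the one-dimensional marginals. Uniqueness of these marginals for every initial law implies uniqueness in law \cite[Theorem 4.4.2]{EK86}.

Finally, the martingale problem identifies $q(\cY_s,r)\mu(\dd r)\dd s$ as the compensator of the jump measure of $\cY$ \cite[Theorem II.2.42]{JS03}. The measure $\mu$ is infinite and has no atoms, and $q\ge\frac12$. So $\cY$ increases strictly to infinity and has no jump of size $1$. In particular it spends zero time at $t$, and therefore has no jump from $t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKQ14} T. Alberts, K. Khanin and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42, 2014.

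\bibitem{Ale08} K. S. Alexander. The effect of disorder on polymer depinning transitions. \emph{Comm. Math. Phys.} 279, 2008.

\bibitem{Bas88} R. F. Bass. Uniqueness in law for pure jump Markov processes. \emph{Probab. Theory Related Fields} 79, 1988.

\bibitem{Ber13} Q. Berger. Comments on the influence of disorder for pinning model in correlated Gaussian environment. \emph{ALEA} 10, 2013. arXiv:1301.5307.

\bibitem{Ber14} Q. Berger. Pinning model in random correlated environment: appearance of an infinite disorder regime. \emph{J. Stat. Phys.} 155, 2014. arXiv:1303.2990.

\bibitem{CSZ16} F. Caravenna, R. Sun and N. Zygouras. The continuum disordered pinning model. \emph{Probab. Theory Related Fields} 164, 2016.

\bibitem{CSZ17} F. Caravenna, R. Sun and N. Zygouras. Polynomial chaos and scaling limits of disordered systems. \emph{J. Eur. Math. Soc.} 19, 2017.

\bibitem{CTT17} F. Caravenna, F. L. Toninelli and N. Torri. Universality for the pinning model in the weak coupling regime. \emph{Ann. Probab.} 45, 2017.

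\bibitem{CD20} S. Chatterjee and A. Dunlap. Constructing a solution of the $(2+1)$-dimensional KPZ equation. \emph{Ann. Probab.} 48, 2020.

\bibitem{EK86} S. N. Ethier and T. G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{FMM} L. Ferdinand, S. Mackowiak and A. Minguella. Stochastic PDE construction of some non-local or non-translation-invariant Anderson operators in the full subcritical regime. arXiv:2610.05391.

\bibitem{Gia07} G. Giacomin. \emph{Random Polymer Models}. Imperial College Press, 2007.

\bibitem{GT06} G. Giacomin and F. L. Toninelli. Smoothing effect of quenched disorder on polymer depinning transitions. \emph{Comm. Math. Phys.} 266, 2006.

\bibitem{GO11} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.

\bibitem{HL15} M. Hairer and C. Labb\'e. A simple construction of the continuum parabolic Anderson model on $\R^2$. \emph{Electron. Commun. Probab.} 20, 2015.

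\bibitem{JS03} J. Jacod and A. N. Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Second edition, Springer, 2003.

\bibitem{LSWZ25} Z. Li, J. Song, R. Wei and H. Zhang. On a pinning model in correlated Gaussian random environments. arXiv:2501.00445.

\bibitem{LSWZ26} Z. Li, J. Song, R. Wei and H. Zhang. On a fractional stochastic heat equation arising from the disordered pinning model. arXiv:2603.01823.

\bibitem{LOTT} P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. \emph{Invent. Math.} 237, 2024.

\bibitem{Nua06} D. Nualart. \emph{The Malliavin Calculus and Related Topics}. Second edition, Springer, 2006.

\bibitem{Poi13} J. Poisat. Ruelle--Perron--Frobenius operator approach to the annealed pinning model with Gaussian long-range correlated disorder. arXiv:1211.4816.

\bibitem{SWW26} J. Song, M. Wang and R. Wei. Scaling limit for the pinning model in correlated Gaussian environment beyond the $L^2$-regime. arXiv:2609.03607.

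\bibitem{Tem} M. Tempelmayr. Characterizing models in regularity structures: a quasilinear case. \emph{Probab. Theory Related Fields}.

\bibitem{Ton08} F. L. Toninelli. A replica-coupling approach to disordered pinning models. \emph{Comm. Math. Phys.} 280, 2008.

\bibitem{Ust95} A. S. \"Ust\"unel. \emph{An Introduction to Analysis on Wiener Space}. Lecture Notes in Math. 1610, Springer, 1995.

\bibitem{WH83} A. Weinrib and B. I. Halperin. Critical phenomena in systems with long-range-correlated quenched disorder. \emph{Phys. Rev. B} 27, 1983.

\end{thebibliography}

\end{document}
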